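\documentclass[reqno,11pt]{amsproc}
\usepackage{amssymb,amsmath,amsthm,mathtools,geometry,enumitem,hyperref}

\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\newterm}[1]{\textbf{#1}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}

\theoremstyle{plain}
\newtheorem*{repinner}{\reptitle}
\newenvironment{rep}[2]{\def\reptitle{#1 \ref{#2}}\begin{repinner}}{\end{repinner}}
\swapnumbers
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{prob}[thm]{Problem}
\theoremstyle{remark}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\setlist[enumerate]{label=(\alph*),itemsep=4pt}
\setlist[itemize]{label=$\triangleright$,itemsep=4pt}

\title[The entanglement-assisted Shannon capacity]{The preordered semiring of graphs\\ and the entanglement-assisted Shannon capacity}
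\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
By Strassen's Vergleichsstellensatz, the entanglement-assisted Shannon capacity of a graph is a minimum over the monotone homomorphisms of a preordered semiring. Two formulas for this minimum have been conjectured. One is the Lov\'asz number. The other is the quantum Shannon capacity, which allows only projective measurements on maximally entangled states. It is known that they cannot both be correct. We prove that neither is.

Our first main result constructs a new monotone homomorphism from the trace norm. It yields graphs whose assisted capacity is within a factor $1+\varepsilon$ of the independence number, while the Lov\'asz number is exponentially larger. It follows that the entanglement-assisted zero-error capacity of classical channels is not additive. Our second main result constructs graphs whose assisted capacity exceeds the real Haemers bound, and hence the quantum Shannon capacity, by an arbitrarily large factor.
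\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A Vergleichsstellensatz compares large powers of two elements of a preordered semiring in terms of the monotone homomorphisms out of that semiring. The first theorem of this kind is due to Strassen~\cite{strassen}. Fritz~\cite{fritz} developed a general theory, with the Shannon capacity of graphs and quantum information among its motivations. In any application, the remaining task is to find the homomorphisms. This paper concerns a semiring in which a single homomorphism was expected to determine the capacity.

A noisy classical channel has a confusability graph $G$, and its optimal zero-error rate is the logarithm of the \newterm{Shannon capacity} $\Theta(G)$~\cite{shannon}. If sender and receiver share entanglement, one obtains the \newterm{entanglement-assisted Shannon capacity} $\Theta_*(G)$~\cite{CLMW}. If they may only use projective measurements on a maximally entangled state, one obtains the \newterm{quantum Shannon capacity} $\Theta_q(G)$~\cite{MR,LZ}. Writing $\vartheta$ for the Lov\'asz number~\cite{lovasz}, we have
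\[
\Theta(G) \le \Theta_q(G) \le \Theta_*(G) \le \vartheta(G).
\]
The first inequality can be strict~\cite{LMMOR}. The last is due to Beigi~\cite{beigi} and to Duan, Severini and Winter~\cite{DSW}. Two conjectures concern the position of $\Theta_*$ in this chain:
\begin{enumerate}[label=(\Roman*)]
\item $\Theta_* = \vartheta$ (see \cite{beigi,CMRSSW}).
\item $\Theta_* = \Theta_q$ (see \cite{MR}).
\end{enumerate}
Li and Zuiddam~\cite{LZ} proved that $\Theta_q \ne \vartheta$, so that at least one of them fails. To our knowledge, each has remained open. We disprove both.

Our first main result provides a new monotone homomorphism. Let $\nu(G)$ be the infimum of the trace norms $\|T\|_1$ of matrices $T$ for which there are orthogonal projections $P_x, Q_x$, indexed by the vertices, such that
\[
\|P_x T Q_x\|_1 \ge 1 \quad \text{for all } x, \qquad P_x T Q_y = 0 \quad \text{for all distinct non-adjacent } x,y.
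\]
We call $\nu$ the \newterm{nuclear bound}.

\begin{rep}{Theorem}{nuthm}
The nuclear bound is additive under disjoint union, multiplicative under strong product, normalized, and monotone with respect to the entanglement-assisted preorder. In particular, $\Theta_*(G) \le \nu(G)$ for every graph $G$.
\end{rep}

This bound can be nearly exact on graphs for which the Lov\'asz number is very far from the truth.

\begin{rep}{Theorem}{nottheta}
For every $\varepsilon > 0$ there are $c > 0$ and graphs $G$ of arbitrarily large independence number $\alpha(G)$ such that
\[
\alpha(G) \le \Theta_*(G) \le (1+\varepsilon)\,\alpha(G), \qquad \vartheta(G) \ge 2^{c\,\alpha(G)}.
\]
\end{rep}

Conjecture (I) would have made $\log \Theta_*$ additive under parallel use of channels, as the entanglement-assisted capacity with vanishing error is~\cite{BSST}. This weaker property fails too (Corollary~\ref{nonadd}).

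Our second main result disproves Conjecture (II).

\begin{rep}{Theorem}{notq}
For every $n \ge 1$ there is a graph $G_n$ with
\[
\Theta_q(G_n) \le 18440\, n \cdot 2305^n, \qquad \Theta_*(G_n) \ge 2306^n.
\]
The upper bound is a Haemers rank bound over $\R$. The lower bound is attained with one use of the channel and a maximally entangled state.
\end{rep}

Thus non-projective measurements increase the asymptotic zero-error rate. We do not know whether non-maximally entangled states increase it further (Problem~\ref{problem}).

\subsection*{The role of rank}

Both main results concern Haemers' method~\cite{haemers}, which bounds $\Theta(G)$ by the rank of any matrix with unit diagonal that vanishes on distinct non-adjacent vertices. Over $\R$ and $\C$ this rank also bounds $\Theta_q(G)$~\cite{LZ}. The proof of that fact uses that the outcomes belonging to one message are mutually orthogonal.

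For a general measurement they are not, and their cross terms can cancel against the off-diagonal entries of the matrix. Theorem~\ref{notq} arranges such a cancellation. Theorem~\ref{nuthm} limits how much it can gain: the rank remains a valid bound after multiplication by a factorization norm of the matrix (Example~\ref{rankgamma}).

\subsection*{Relation to earlier work}

The dual description of $\Theta$ by monotone homomorphisms is due to Zuiddam~\cite{zuiddam}, and that of $\Theta_q$ and $\Theta_*$ to Li and Zuiddam~\cite{LZ}. Wang and Duan~\cite{WD} refuted the analogue of Conjecture (I) for quantum channels, using a channel that is not classical. The question whether projective measurements on maximally entangled states suffice for classical channels has recently been recalled in~\cite{BMZ}.

Several of our techniques have precedents. The proof that $\nu$ is multiplicative follows the treatment of the fractional Haemers bound by Bukh and Cox~\cite{BC}. The matrix in Section~\ref{sec_theta} is the one behind the classical rank bound for equidistant codes. Non-additivity is obtained by pairing a graph with its complement, as in~\cite{haemers,alon}. The use of tensor products with a small configuration to derive rank inequalities appears in matroid theory~\cite{berczi}, and the way in which we generate the traceless $3 \times 3$ matrices is familiar from incidence geometry~\cite{cooperstein}. Passing from triangular to diagonal patterns through level sets is standard in the theory of Sperner capacity~\cite{GKV}.

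\subsection*{Summary}

\begin{itemize}
\item Section~\ref{sec_prelim} defines the two preorders and states the known results that we use.
\item Section~\ref{sec_ineq} proves a trace norm inequality for biorthogonal systems.
\item Section~\ref{sec_nu} deduces from it that $\nu$ is a monotone homomorphism.
\item Section~\ref{sec_theta} compares $\nu$ with $\vartheta$, disproves Conjecture (I) and derives non-additivity.
\item Section~\ref{sec_stair} constructs a triangular basis of product vectors in which one position can be filled in two non-orthogonal ways.
\item Section~\ref{sec_q} turns this basis into a code and disproves Conjecture (II).
\end{itemize}

\subsection*{Our conventions}

\begin{itemize}
\item Graphs are finite and simple. Two vertices are \newterm{confusable} if they are equal or adjacent, and \newterm{distinguishable} otherwise.
\item All vector spaces are finite-dimensional. Real matrices are regarded as complex ones where necessary.
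\item We write $[m] = \{1,\ldots,m\}$, and $e_1, e_2, \ldots$ for standard basis vectors.
\end{itemize}

\section{Two preorders on the semiring of graphs}
\label{sec_prelim}

Isomorphism classes of graphs form a semiring under disjoint union $\sqcup$ and strong product $\boxtimes$. Two vertices of $G \boxtimes H$ are confusable if and only if they are confusable in both coordinates. A natural number $K$ corresponds to the edgeless graph on $K$ vertices.

\begin{defn}[{\cite{BBLPS,MR,LZ}}]
\label{preorders}
We write $G \le_* H$ if there are a density operator $\rho$ and positive semidefinite operators $\rho_g^h$, for $g \in V(G)$ and $h \in V(H)$, such that:
\begin{enumerate}
\item $\sum_h \rho_g^h = \rho$ for all $g$.
\item $\rho_g^h \rho_{g'}^{h'} = 0$ whenever $g,g'$ are distinguishable and $h,h'$ are confusable.
\end{enumerate}
We write $G \le_q H$ if one can take $\rho = 1/D$ on some $\C^D$, with every $D\rho_g^h$ a projection.
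\end{defn}

For $G = K$ this describes a zero-error code with $K$ messages. To send $g$, the sender performs a measurement on her half of a shared state and feeds the outcome $h$ into the channel. The receiver is left with the subnormalized state $\rho_g^h$. We put
\[
\alpha_*(H) \coloneqq \max\{K \in \N \mid K \le_* H\}, \qquad \Theta_*(H) \coloneqq \sup_n \alpha_*(H^{\boxtimes n})^{1/n},
\]
and define $\alpha_q$ and $\Theta_q$ in the same way from $\le_q$.

Both relations are semiring preorders satisfying the hypotheses of Strassen's Vergleichsstellensatz~\cite[Theorem~8.1]{fritz}. A \newterm{spectral point} will mean a semiring homomorphism from graphs to $\R_+$ that is monotone with respect to $\le_*$.

\begin{thm}[Li and Zuiddam~\cite{LZ}]
\label{duality}
For every graph $G$, the capacity $\Theta_*(G)$ is the minimum of $f(G)$ over all spectral points $f$. The Lov\'asz number is a spectral point.
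\end{thm}

We also use two results of Lov\'asz~\cite{lovasz}. First, $\vartheta(G)$ is the maximum of $\sum_{x,y} B(x,y)$ over the positive semidefinite matrices $B$ of trace one that vanish on adjacent pairs. Second, if $G$ is vertex-transitive with complement $\overline{G}$, then $\vartheta(G)\vartheta(\overline{G}) = |V(G)|$.

A matrix $M$ \newterm{fits} $G$ if $M(x,x) = 1$ for all vertices $x$, and $M(x,y) = 0$ for all distinguishable $x,y$. We include the short proof of the following known bound.

\begin{lem}[{\cite{haemers,LZ}}]
\label{haemerslem}
If a complex matrix $M$ fits $G$, then $\Theta_q(G) \le \rank M$.
\end{lem}

\begin{proof}
Let the projections $P_k^x$ on $\C^D$ witness $K \le_q G$. For fixed $k$ they sum to the identity, so they are mutually orthogonal. Hence
\[
\sum_{x,y} M(x,y) P_k^x P_l^y = \delta_{kl} 1_D .
\]
This factors the identity matrix of size $KD$ through $M \otimes 1_D$, so $K \le \rank M$. Now apply this to $M^{\otimes n}$, which fits $G^{\boxtimes n}$.
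\end{proof}

\section{A trace norm inequality for biorthogonal systems}
\label{sec_ineq}

Let $T$ be an operator on a Hilbert space. For subspaces $A$ and $B$ with orthogonal projections $P_A$ and $P_B$, we write
\[
T[A,B] \coloneqq P_A T P_B .
\]
The following is the usual pinching inequality if the $A_k$ are mutually orthogonal and the $B_k$ are too. We need it without these assumptions.

\begin{lem}
\label{biorth}
Let $A_1,\ldots,A_K$ and $B_1,\ldots,B_K$ be subspaces with $T[A_k,B_l] = 0$ for $k \ne l$. Then
\[
\sum_{k=1}^K \|T[A_k,B_k]\|_1 \le \|T\|_1 .
\]
\end{lem}

\begin{proof}
List the nonzero singular values of all the $T[A_k,B_k]$ together as $\sigma_1 \ge \cdots \ge \sigma_m$. Choose corresponding left and right unit singular vectors $a_i$ and $b_i$, which lie in the respective $A_k$ and $B_k$. Then $\langle a_i, T b_j \rangle = \sigma_i \delta_{ij}$. Within one block this is the singular value decomposition, and between different blocks it is the hypothesis. In particular, $m \le \rank T$.

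Let $\tau_1 \ge \tau_2 \ge \cdots$ be the singular values of $T$. By Hadamard's inequality, a wedge product of unit vectors has norm at most $1$. So for every $j \le m$,
\[
\sigma_1 \cdots \sigma_j = \big\langle a_1 \wedge \cdots \wedge a_j,\, (\Lambda^j T)(b_1 \wedge \cdots \wedge b_j) \big\rangle \le \|\Lambda^j T\| = \tau_1 \cdots \tau_j .
\]
Thus $(\log \sigma_i)_{i \le m}$ is weakly majorized by $(\log \tau_i)_{i \le m}$. Weak majorization is preserved by increasing convex functions~\cite[Section~II.3]{bhatia}. Applying the exponential gives $\sum_i \sigma_i \le \sum_i \tau_i$.
\end{proof}

\section{The nuclear bound}
\label{sec_nu}

\begin{defn}
A \newterm{model} of a graph $G$ consists of an operator $T$ on a Hilbert space and subspaces $A_x, B_x$ for $x \in V(G)$, such that:
\begin{enumerate}
\item $\|T[A_x,B_x]\|_1 \ge 1$ for all $x$.
\item $T[A_x,B_y] = 0$ for all distinguishable $x,y$.
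\end{enumerate}
The \newterm{nuclear bound} $\nu(G)$ is the infimum of $\|T\|_1$ over all models.
\end{defn}

The identity on $\C^{V(G)}$ with the coordinate lines is a model. Hence $1 \le \nu(G) \le |V(G)|$ for nonempty $G$, and the empty graph has value $0$.

\begin{ex}
\label{rankgamma}
Suppose that $M(x,y) = \langle a_x, b_y \rangle$ fits $G$, where the vectors $a_x, b_x \in \C^r$ have squared norm at most $\gamma$. Then $T = \gamma 1_r$ together with the lines spanned by $a_x$ and $b_x$ is a model. Therefore $\nu(G) \le \gamma r$.
\end{ex}

\begin{thm}
\label{nuthm}
The nuclear bound is additive under disjoint union, multiplicative under strong product, normalized, and monotone with respect to the entanglement-assisted preorder. In particular, $\Theta_*(G) \le \nu(G)$ for every graph $G$.
\end{thm}

\begin{proof}
We have already seen that $\nu(0) = 0$ and $\nu(1) = 1$. Let $G$ and $H$ be nonempty.

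\begin{enumerate}
\item Additivity.

The direct sum of models of $G$ and $H$ is a model of $G \sqcup H$, so $\nu$ is subadditive. Conversely, take a model of $G \sqcup H$. Put $A_G \coloneqq \sum_{g \in V(G)} A_g$, and define $B_G$, $A_H$ and $B_H$ likewise. The operator $T[A_G,B_G]$ with the subspaces $A_g, B_g$ is a model of $G$, and similarly for $H$. Since $T[A_G,B_H] = T[A_H,B_G] = 0$, Lemma~\ref{biorth} gives $\nu(G) + \nu(H) \le \|T\|_1$.

\item Multiplicativity.

The tensor product of models of $G$ and $H$ is a model of $G \boxtimes H$, so $\nu$ is submultiplicative. Conversely, take a model of $G \boxtimes H$, and put
\[
A_g \coloneqq \sum_h A_{(g,h)}, \qquad B_g \coloneqq \sum_h B_{(g,h)} .
\]
For fixed $g$, the operator $T[A_g,B_g]$ with the subspaces $A_{(g,h)}, B_{(g,h)}$ is a model of $H$. Its trace norm is therefore at least $\nu(H)$. Also $T[A_g,B_{g'}] = 0$ for distinguishable $g,g'$. Hence $T/\nu(H)$ with the subspaces $A_g,B_g$ is a model of $G$, and $\|T\|_1 \ge \nu(G)\nu(H)$.

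\item Monotonicity.

Let $\rho$ and $\rho_g^h$ witness $G \le_* H$. After restricting to its support, we can assume that $\rho$ is invertible. The operators $E_g^h \coloneqq \rho^{-1/2} \rho_g^h \rho^{-1/2}$ satisfy $\sum_h E_g^h = 1$. Given a model $(T,A_h,B_h)$ of $H$, define the block rows
\[
U_g \coloneqq \Big( P_{A_h} \otimes (E_g^h)^{1/2} \Big)_{h \in V(H)}, \qquad W_g \coloneqq \Big( P_{B_h} \otimes (E_g^h)^{1/2} \Big)_{h \in V(H)} .
\]
They are contractions, since $U_g U_g^* = \sum_h P_{A_h} \otimes E_g^h \le 1$ and likewise for $W_g$. The $(h,h')$ block of $U_g^* (T \otimes \rho) W_{g'}$ is
\begin{equation}
\label{block}
T[A_h,B_{h'}] \otimes (E_g^h)^{1/2} \rho\, (E_{g'}^{h'})^{1/2} .
\end{equation}

Suppose that $g,g'$ are distinguishable. If $h,h'$ are distinguishable, then the first factor in \eqref{block} vanishes. Otherwise
\[
E_g^h \rho E_{g'}^{h'} = \rho^{-1/2} \rho_g^h \rho_{g'}^{h'} \rho^{-1/2} = 0 .
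\]
Then the second factor vanishes, because a positive semidefinite operator has the same range as its square root. So $U_g^* (T \otimes \rho) W_{g'} = 0$.

For $g = g'$, the $h$-th diagonal block \eqref{block} has trace norm at least $\tr \rho_g^h$. By pinching, $\|U_g^* (T \otimes \rho) W_g\|_1 \ge \tr \rho = 1$.

Let $A'_g$ and $B'_g$ be the ranges of $U_g$ and $W_g$. Then $(T \otimes \rho)[A'_g,B'_{g'}] = 0$ for distinguishable $g,g'$. Moreover
\[
U_g^* (T \otimes \rho) W_g = U_g^* \, (T \otimes \rho)[A'_g,B'_g] \, W_g ,
\]
so that $\|(T \otimes \rho)[A'_g,B'_g]\|_1 \ge 1$. We have obtained a model of $G$ with trace norm $\|T \otimes \rho\|_1 = \|T\|_1$. Hence $\nu(G) \le \nu(H)$.
\end{enumerate}

Finally, $K \le_* G^{\boxtimes n}$ implies $K = \nu(K) \le \nu(G)^n$, which gives the last claim.
\end{proof}

\section{The assisted capacity is not the Lov\'asz number}
\label{sec_theta}

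Throughout this section, $k$ is a positive even integer, $t$ is a positive integer, and $m \coloneqq 2k + t$. Let $G_{m,k}$ be the graph on $\{\pm 1\}^m$ in which two vertices are distinguishable if and only if their Hamming distance is exactly $k$. Equivalently, their inner product is $t$. This graph is vertex-transitive.

\begin{lem}
\label{nuupper}
We have $\nu(G_{m,k}) \le (m + \sqrt{t})^2/(2k)$.
\end{lem}

\begin{proof}
Put $a^2 \coloneqq m/(m+\sqrt{t})$ and $b^2 \coloneqq \sqrt{t}/(m+\sqrt{t})$. Consider the unit vectors and the operator
\[
u_x \coloneqq \Big( \frac{a x}{\sqrt{m}},\, b \Big) \in \R^m \oplus \R, \qquad T \coloneqq \frac{m}{2ka^2}\, 1_m \oplus \Big( -\frac{t}{2kb^2} \Big).
\]
Then $\langle u_x, T u_y \rangle = (\langle x,y \rangle - t)/(2k)$. This equals $1$ for $x = y$ and vanishes on distinguishable pairs. So taking $A_x = B_x$ to be the line spanned by $u_x$ gives a model. Its trace norm is $(m^2/a^2 + t/b^2)/(2k)$, which is the stated value.
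\end{proof}

\begin{lem}
\label{thetalower}
If $t \le m/4$, then $\vartheta(G_{m,k}) \ge 2^{t^2/(4m)}/\sqrt{m+1}$.
\end{lem}

\begin{proof}
Let $A$ be the adjacency matrix of the distance-$k$ relation, divided by $\binom{m}{k}$. The characters of weight $j$ form a space of dimension $\binom{m}{j}$ on which $A$ acts by a scalar $\mu_j$. These scalars are normalized Krawtchouk values~\cite[Chapter~5]{MS} and satisfy
\begin{equation}
\label{recurrence}
\mu_0 = 1, \qquad \mu_1 = \frac{t}{m}, \qquad (m-j)\mu_{j+1} = t\mu_j - j\mu_{j-1}.
\end{equation}
Since $k$ is even, we also have $\mu_{m-j} = \mu_j$.

As $\tr A = 0$, the least eigenvalue is negative; call it $-\mu$. The matrix $2^{-m}(1 + A/\mu)$ is positive semidefinite, has trace one and vanishes on the edges of $G_{m,k}$. Summing its entries gives
\begin{equation}
\label{hoffman}
\vartheta(G_{m,k}) \ge 1 + \mu^{-1}.
\end{equation}

Put $\tau \coloneqq t/m$ and $\ell \coloneqq \lceil \tau^2 m/4 \rceil$. We claim that $\mu_j \ge \frac{\tau}{2}\mu_{j-1} > 0$ for $1 \le j \le \ell$. This is clear for $j = 1$. If it holds for some $j < \ell$, then $j < \tau^2 m/4$, and \eqref{recurrence} gives
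\[
(m-j)\mu_{j+1} \ge \Big( t - \frac{2j}{\tau} \Big) \mu_j \ge \frac{t}{2}\,\mu_j .
\]
This proves the claim for $j+1$.

It follows that $-\mu = \mu_j$ for some $j$ with $\ell < j < m - \ell$. The function $x \mapsto (m/x)^x$ is increasing up to $m/e$, and $\ell \le m/64 + 1 \le m/e$. Therefore
\[
\binom{m}{j} \ge \binom{m}{\ell} \ge \Big( \frac{m}{\ell} \Big)^{\ell} \ge \Big( \frac{4}{\tau^2} \Big)^{\tau^2 m/4} .
\]
The binary entropy satisfies $h(p) \ge 4p(1-p)$, which at $p = k/m$ gives
\[
\binom{m}{k} \ge \frac{2^{m h(k/m)}}{m+1} \ge \frac{2^{m(1-\tau^2)}}{m+1}.
\]
Combining these estimates with $\binom{m}{j}\mu^2 \le \tr A^2 = 2^m/\binom{m}{k}$ and $\tau \le 1/4$, we obtain
\[
\mu^2 \le (m+1)\,(4\tau^2)^{\tau^2 m/4} \le (m+1)\, 2^{-\tau^2 m/2}.
\]
The lemma now follows from \eqref{hoffman}.
\end{proof}

\begin{thm}
\label{nottheta}
For every $\varepsilon > 0$ there are $c > 0$ and graphs $G$ of arbitrarily large independence number $\alpha(G)$ such that
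\[
\alpha(G) \le \Theta_*(G) \le (1+\varepsilon)\,\alpha(G), \qquad \vartheta(G) \ge 2^{c\,\alpha(G)}.
\]
\end{thm}

\begin{proof}
Fix $0 < \eta \le 1/4$ with $(1+\eta/2)^2 < 1 + \varepsilon$. Let $k$ be a large power of two, put $t \coloneqq \lceil \eta k \rceil$, and take $G \coloneqq G_{m,k}$. The rows of a Hadamard matrix of order $2k$, padded with $t$ ones, are pairwise at distance $k$. By Theorem~\ref{nuthm} and Lemma~\ref{nuupper},
\[
2k \le \alpha(G) \le \Theta_*(G) \le \nu(G) \le \frac{(2k + t + \sqrt{t})^2}{2k} \le (1+\varepsilon)\, 2k
\]
for large $k$. Since $t \le m/4$ and $m \le 3k$, Lemma~\ref{thetalower} gives $\vartheta(G) \ge 2^{\eta^2 k/12}/\sqrt{3k+1}$. So any $c < \eta^2/(24(1+\varepsilon))$ works for large $k$.
\end{proof}

\begin{ex}
The separation is already visible for $m = 24$ and $k = 6$. By \eqref{recurrence}, the numbers $\binom{24}{6}\mu_j$ for $j = 0,\ldots,12$ are
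\begin{gather*}
134596,\ 67298,\ 29260,\ 9842,\ 1444,\ -1102,\ -1076,\\
-350,\ 196,\ 322,\ 140,\ -110,\ -220 .
\end{gather*}
The derivation of \eqref{hoffman} did not use $t \le m/4$. Together with Lemma~\ref{nuupper}, it gives
\[
\Theta_*(G_{24,6}) < 63, \qquad \vartheta(G_{24,6}) > 123 .
\]
\end{ex}

\begin{cor}
\label{nonadd}
Each of the ratios
\[
\frac{\Theta_*(G \boxtimes H)}{\Theta_*(G)\,\Theta_*(H)}, \qquad \frac{\Theta_*(G \sqcup H)}{\Theta_*(G) + \Theta_*(H)}
\]
is unbounded as $G$ and $H$ range over nonempty graphs. In particular, there is no pointwise least spectral point.
\end{cor}

\begin{proof}
Take the graphs $G$ from the proof of Theorem~\ref{nottheta}, for which $\vartheta(G)/\nu(G)$ tends to infinity. Write $v \coloneqq |V(G)|$. The diagonal is an independent set in $G \boxtimes \overline{G}$, so $v \le_* G \boxtimes \overline{G}$. On the other hand,
\[
\Theta_*(G)\,\Theta_*(\overline{G}) \le \nu(G)\,\vartheta(\overline{G}) = v\,\frac{\nu(G)}{\vartheta(G)} .
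\]
This deals with the first ratio.

For the second, put $a \coloneqq \lceil \vartheta(\overline{G}) \rceil$ and $b \coloneqq \lceil \nu(G) \rceil$. Every spectral point satisfies $f(G)f(\overline{G}) \ge v$, and hence $a f(G) + b f(\overline{G}) \ge 2\sqrt{abv}$. By Theorem~\ref{duality},
\[
\Theta_*(aG \sqcup b\overline{G}) \ge 2\sqrt{abv}, \qquad \Theta_*(aG) + \Theta_*(b\overline{G}) \le a\nu(G) + b\vartheta(\overline{G}) \le 2ab .
\]
The quotient is at least $\sqrt{v/(ab)} \ge \frac{1}{2}\sqrt{\vartheta(G)/\nu(G)}$.

Finally, a least spectral point would equal $\Theta_*$ by Theorem~\ref{duality}, and would make $\Theta_*$ multiplicative.
\end{proof}

\section{Staircases}
\label{sec_stair}

Throughout this section, $V$ is a Euclidean space and $N$ is a real vector space. In the next section, $V$ will carry the measurements and $N$ the Haemers matrix.

\begin{defn}
A \newterm{triple} in $V \otimes N$ is an element $(s,n,\psi) \in V \times N \times N^*$ with $s \ne 0$ and $\psi(n) = 1$. Its \newterm{direction} is $s$, its \newterm{vector} is $s \otimes n$, and its \newterm{functional} is $\langle s,\cdot \rangle \otimes \psi$.

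A \newterm{staircase} is a finite sequence of nonempty finite sets of triples, called \newterm{steps}, such that the functional of each triple vanishes on the vectors of all triples in earlier steps. It is \newterm{simple} if each step has one element, and \newterm{full} if it has $\dim V \cdot \dim N$ steps.
\end{defn}

Thus if $(s,n,\psi)$ lies in a later step than $(s',n',\psi')$, then $s \perp s'$ or $\psi(n') = 0$. Nothing is required within a step.

Applying an orthogonal map of $V$ to all directions preserves staircases. Full staircases in $V \otimes N_1$ and $V \otimes N_2$ concatenate to a full staircase in $V \otimes (N_1 \oplus N_2)$, where functionals are extended by zero.

\begin{lem}
\label{glue}
Let $F_1,\ldots,F_m \subseteq V \otimes N$ be subspaces, each of the form $A \otimes B$, and let $I \subseteq [m]$. Suppose that:
\begin{enumerate}
\item For each $t \notin I$, there is a simple staircase $\mathcal{B}_t$ with $\dim F_t$ steps, each of whose vectors lies in $F_t \cap F_{t'}$ for some $t' < t$.
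\item There is a staircase $\mathcal{C}$ with $\sum_{t \in I} \dim F_t$ steps, each of whose vectors lies in some $F_t$.
\end{enumerate}
Then there is a full staircase in $V \otimes (N \otimes \R^m)$ consisting of one-element steps and a copy of each step of $\mathcal{C}$, with the same directions.
\end{lem}

\begin{proof}
Write $D \coloneqq \dim V \cdot \dim N$. For each $t$ there is a simple staircase $\mathcal{T}_t$ with $D - \dim F_t$ steps whose functionals vanish on $F_t = A \otimes B$. Indeed, choose an orthonormal basis $(a_i)$ of $V$ extending one of $A$, and a basis $(b_j)$ of $N$ extending one of $B$. Then list the triples $(a_i,b_j,b_j^*)$ with $a_i \otimes b_j \notin F_t$ in any order.

Let $f_1,\ldots,f_m$ be the standard basis of $\R^m$, and put $\sigma \coloneqq \sum_t f_t^*$. We form a sequence in three consecutive parts. The order within each $\mathcal{B}_t$, $\mathcal{C}$ and $\mathcal{T}_t$ is kept.
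\begin{enumerate}[label=(\roman*)]
\item Run through $t \notin I$ in increasing order. For each $(s,n,\psi)$ in $\mathcal{B}_t$, choose $t' < t$ with $s \otimes n \in F_t \cap F_{t'}$, and take
\[
\big(s,\ n \otimes (f_t - f_{t'}),\ \psi \otimes f_t^*\big).
\]
\item For each $(s,n,\psi)$ in $\mathcal{C}$, choose $t$ with $s \otimes n \in F_t$, and take $(s,\ n \otimes f_t,\ \psi \otimes \sigma)$. Group these into steps as in $\mathcal{C}$.
\item Run through $t \in [m]$. For each $(s,n,\psi)$ in $\mathcal{T}_t$, take $(s,\ n \otimes f_t,\ \psi \otimes f_t^*)$.
\end{enumerate}

We check that each functional kills the earlier vectors. In part (i), $f_t^*$ kills the vectors with smaller index, since they only involve $f_u$ with $u < t$. For equal indices we use that $\mathcal{B}_t$ is a staircase. In part (ii), $\sigma$ kills all vectors of part (i), and $\mathcal{C}$ is a staircase.

All vectors of parts (i) and (ii) lie in $\bigoplus_t F_t \otimes f_t$, on which the functionals of part (iii) vanish. Within part (iii), we use $f_t^*(f_u) = 0$ for different indices and the staircase $\mathcal{T}_t$ for equal ones.

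The number of steps is
\[
\sum_{t \notin I} \dim F_t + \sum_{t \in I} \dim F_t + \sum_{t=1}^m (D - \dim F_t) = mD . \qedhere
\]
\end{proof}

\begin{prop}
\label{doubled}
There is a full staircase in $\R^3 \otimes \R^{48}$ in which one step consists of two triples whose directions enclose the angle $\pi/4$, and every other step has one element.
\end{prop}

\begin{proof}
We apply Lemma~\ref{glue} with $V = N = \R^3$, identifying $N^*$ with $N$ through the standard inner product. We use the following sixteen two-dimensional subspaces, in the order listed. Here $\{i,j,k\} = \{1,2,3\}$.
\begin{enumerate}[label=(\roman*)]
\item The four spaces $h^\perp \otimes h$, where $h$ is one of
\[
(1,1,1), \quad (1,-1,-1), \quad (-1,1,-1), \quad (-1,-1,1).
\]
Their indices form the set $I$.
\item The six spaces $y \otimes y^\perp$ with $y = e_i \pm e_j$ and $i < j$. Each such $y$ is orthogonal to two of the vectors in (i), say $h$ and $h'$, which are linearly independent. For $\mathcal{B}_t$ take $(y,h,\psi)$ followed by $(y,h',\psi')$, where $\psi(h) = \psi'(h') = 1$ and $\psi'(h) = 0$. Both vectors lie in spaces from (i).
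\item The three spaces $e_k^\perp \otimes e_k$. For $\mathcal{B}_t$ take $(e_i+e_j,e_k,e_k)$ and $(e_i-e_j,e_k,e_k)$. Their directions are orthogonal, and both vectors lie in spaces from (ii).
\item The three spaces $e_i \otimes e_i^\perp$. For $\mathcal{B}_t$ take $(e_i,e_j,e_j)$ and $(e_i,e_k,e_k)$. Both vectors lie in spaces from (iii).
\end{enumerate}

The staircase $\mathcal{C}$ must have eight steps, and we take the following.
\[
\begin{array}{c|ccc}
\text{step} & s & n & \psi \\ \hline
1 & e_2 & e_1 & e_1 \\
2 & e_1 - e_2 & e_1 + e_2 & e_2 \\
3 & e_1 & e_2 & e_2 - e_1 \\
3 & e_1 + e_2 & e_2 - e_1 & e_2 \\
4 & e_3 & e_1 & e_1 \\
5 & e_3 & e_2 & e_2 \\
6 & e_2 & e_3 & e_3 \\
7 & e_1 + e_3 & e_3 - e_1 & e_3 \\
8 & e_1 - e_3 & e_1 + e_3 & e_3
\end{array}
\]
In every row we have $\psi(n) = 1$ and $s \perp n$. Hence each vector lies in the space $s \otimes s^\perp$, which occurs in (ii) or (iv).

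It remains to check the vanishing conditions. Step~2 kills step~1 through $\psi$. The first triple of step~3 kills step~1 through $s$ and step~2 through $\psi$. The second kills step~1 through $\psi$ and step~2 through $s$. Steps~4 and~5 kill steps~1--3 through $s$, and step~5 kills step~4 through $\psi$. Steps~6--8 kill steps~1--5 through $\psi$, and their directions are mutually orthogonal.

The two directions in step~3 enclose the angle $\pi/4$, as required.
\end{proof}

\begin{rem}
Normalize the two directions of step~3 to unit length. Their Gram matrix and the matrix of values $\psi(n')$ are
\[
\begin{pmatrix} 1 & 1/\sqrt{2} \\ 1/\sqrt{2} & 1 \end{pmatrix}, \qquad \begin{pmatrix} 1 & 2 \\ 1 & 1 \end{pmatrix},
\]
and their entrywise product has rank one. This is the cancellation mentioned in the introduction. It lets two measurement outcomes share one dimension of $V \otimes N$.
\end{rem}

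\section{The assisted capacity is not the quantum Shannon capacity}
\label{sec_q}

Throughout this section, $r \coloneqq 2305$ and $K \coloneqq r + 1$. A full staircase in $\R^8 \otimes \R^r$ has $8r$ steps. An orthonormal basis of $\R^8$ would use up eight of them, but we now construct a measurement that needs only seven.

\begin{prop}
\label{seed}
There are a finite set $Z$, maps $\kappa : Z \to [K]$ and $\varphi : Z \to [8r]$, positive semidefinite operators $(E_z)_{z \in Z}$ on $\R^8$, and a real $Z \times Z$ matrix $R$ with unit diagonal and rank at most $r$, such that:
\begin{enumerate}
\item\label{complete} $\sum_{z \,:\, \kappa(z) = k} E_z = 1$ for every $k \in [K]$.
\item\label{samestep} If $\varphi(z) = \varphi(z')$, then $\kappa(z) = \kappa(z')$.
\item\label{triangular} If $\varphi(z) > \varphi(z')$, then $E_z E_{z'} = 0$ or $R(z,z') = 0$.
\end{enumerate}
\end{prop}

\begin{proof}
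For a nonzero vector $s$, write $P_s$ for the projection onto its span. If $x$ and $y$ enclose the angle $\pi/4$, then the restriction of $\frac{2}{3}P_x + \frac{1}{2}P_y$ to their plane has trace $\frac{7}{6}$ and determinant $\frac{1}{6}$. Its eigenvalues are thus $1$ and $\frac{1}{6}$. So for each $j \in [6]$ we can find $x_j, y_j \in \R^8$ at angle $\pi/4$ with
\[
\tfrac{2}{3} P_{x_j} + \tfrac{1}{2} P_{y_j} = P_{e_j} + \tfrac{1}{6} P_{e_7} .
\]
Summing over $j$ gives
\begin{equation}
\label{povm}
\sum_{j=1}^6 \Big( \tfrac{2}{3} P_{x_j} + \tfrac{1}{2} P_{y_j} \Big) + P_{e_8} = 1 .
\end{equation}

Regard $\R^3$ as a subspace of $\R^8$. To the staircase of Proposition~\ref{doubled}, append the one-element steps $(e_i,b,b^*)$, where $4 \le i \le 8$ and $b$ runs through a basis of $\R^{48}$. The result is a full staircase in $\R^8 \otimes \R^{48}$, with one two-element step and $383$ one-element steps. For $j \in [6]$, let $\mathcal{S}_j$ be an image of it under an orthogonal map such that the directions in the two-element step are proportional to $x_j$ and $y_j$.

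Identify $\R^8$ with the octonions, and let $L_1,\ldots,L_8$ be the left multiplications by the standard basis elements. These are orthogonal maps, and $L_1 s, \ldots, L_8 s$ is an orthogonal basis for every $s \ne 0$.

Concatenate the $48$ staircases $L_i \mathcal{S}_j$ and the full staircase $(L_i e_8, 1, 1)_{i \in [8]}$ in $\R^8 \otimes \R$. Since $48 \cdot 48 + 1 = r$, this gives a full staircase in $\R^8 \otimes \R^r$. Let $Z$ be the disjoint union of its steps. For $z = (s_z,n_z,\psi_z) \in Z$, let $\varphi(z)$ be the position of its step, and put
\[
R(z,z') \coloneqq \psi_z(n_{z'}), \qquad E_z \coloneqq w_z P_{s_z} .
\]
The weight $w_z$ is $\frac{2}{3}$ or $\frac{1}{2}$ in the two-element steps, according to whether the direction comes from $x_j$ or from $y_j$. It is $1$ otherwise. Then $R$ has unit diagonal and rank at most $r$, and \ref{triangular} is the staircase property.

To define $\kappa$, we partition the steps into classes as follows.
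\begin{itemize}
\item For each $i \in [8]$, the two-element steps of $L_i\mathcal{S}_1, \ldots, L_i\mathcal{S}_6$ and the step $(L_i e_8,1,1)$ form one class. Its operators sum to $1$, by conjugating \eqref{povm} with $L_i$.
\item For each $j \in [6]$ and each one-element step of $\mathcal{S}_j$, its eight images under the $L_i$ form one class. Their directions are an orthogonal basis, so their operators sum to $1$.
\end{itemize}
There are $8 + 6 \cdot 383 = 2306 = K$ classes. Taking $\kappa(z)$ to be the class of the step containing $z$ gives \ref{complete} and \ref{samestep}.
\end{proof}

The vanishing of $R$ in \ref{triangular} is one-sided, whereas Lemma~\ref{haemerslem} needs it on both sides. Passing to a power removes this difference at a cost linear in the exponent.

\begin{thm}
\label{notq}
For every $n \ge 1$ there is a graph $G_n$ with
\[
\Theta_q(G_n) \le 18440\, n \cdot 2305^n, \qquad \Theta_*(G_n) \ge 2306^n.
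\]
The upper bound is a Haemers rank bound over $\R$. The lower bound is attained with one use of the channel and a maximally entangled state.
\end{thm}

\begin{proof}
We use the data of Proposition~\ref{seed}. For $z = (z_1,\ldots,z_n) \in Z^n$, write $\varphi(z) \coloneqq \sum_i \varphi(z_i)$ and $\kappa(z) \coloneqq (\kappa(z_1),\ldots,\kappa(z_n))$. Define
\[
M(z,z') \coloneqq \begin{cases} \prod_{i=1}^n R(z_i,z'_i) & \text{if } \varphi(z) = \varphi(z'), \\ 0 & \text{otherwise.} \end{cases}
\]
Let $G_n$ have vertex set $Z^n$, with distinct $z,z'$ adjacent if and only if $M(z,z') \ne 0$ or $M(z',z) \ne 0$.

By construction, $M$ fits $G_n$. It is block diagonal with at most $8rn$ blocks, each of which is a submatrix of $R^{\otimes n}$. Lemma~\ref{haemerslem} therefore gives
\[
\Theta_q(G_n) \le \rank M \le 8rn \cdot r^n .
\]

For the lower bound, take $[K]^n$ as the set of messages and let $\rho$ be the maximally mixed state on $(\C^8)^{\otimes n}$. Put
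\[
\rho_k^z \coloneqq \begin{cases} 8^{-n} E_{z_1} \otimes \cdots \otimes E_{z_n} & \text{if } \kappa(z) = k, \\ 0 & \text{otherwise.} \end{cases}
\]
By \ref{complete}, we have $\sum_z \rho_k^z = \rho$ for every message $k$.

Now suppose that $k \ne l$ and $\rho_k^z \rho_l^{z'} \ne 0$. We must show that $z$ and $z'$ are distinguishable. We have $\kappa(z) \ne \kappa(z')$, so $z \ne z'$, and $E_{z_i} E_{z'_i} \ne 0$ for all $i$. If $\varphi(z) \ne \varphi(z')$, then $M(z,z') = M(z',z) = 0$ by definition.

So assume $\varphi(z) = \varphi(z')$. By \ref{samestep}, the values $\varphi(z_i)$ and $\varphi(z'_i)$ differ for some $i$. Since their sums agree, there are indices $i$ and $j$ with
\[
\varphi(z_i) > \varphi(z'_i), \qquad \varphi(z'_j) > \varphi(z_j) .
\]
Then \ref{triangular} gives $R(z_i,z'_i) = 0$ and $R(z'_j,z_j) = 0$. Hence again $M(z,z') = M(z',z) = 0$.

This proves $K^n \le_* G_n$, and therefore $\Theta_*(G_n) \ge \alpha_*(G_n) \ge K^n$.
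\end{proof}

In particular, $\Theta_*(G_n)/\Theta_q(G_n)$ grows exponentially in $n$. The theorem also shows that the factor $\gamma$ in Example~\ref{rankgamma} cannot be dropped, and that the real and complex fractional Haemers bounds are not monotone with respect to $\le_*$. Taken together, Theorems~\ref{nottheta} and~\ref{notq} show that each of the inequalities $\Theta_q \le \Theta_* \le \vartheta$ can be strict by an arbitrarily large factor.

Our codes use maximally entangled states, so the following part of the question behind Conjecture (II) is left open.

\begin{prob}
\label{problem}
Is $\Theta_*(G)$ always equal to the capacity obtained by allowing arbitrary measurements but only maximally entangled states?
\end{prob}

\end{document}
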